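\documentclass[11pt,leqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,top=2.5cm,bottom=2.5cm,right=2cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\bx}{\mathbf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}

\title{A Denjoy theorem for typical billiards and twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
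We study the essential invariant curves of convex billiards and area-preserving twist maps, for arbitrary rotation numbers and arbitrarily far from integrability. We prove that Denjoy's theorem holds for them outside a set of infinite codimension. After an arbitrarily small random perturbation of any family with finitely many parameters, every invariant curve of every member of the family is minimal. The perturbation can be real-analytic. If its Fourier coefficients decay polynomially, then all invariant curves, including those at breakdown, have Diophantine rotation number, are bi-H\"older conjugate to rotations, and are differentiable outside a set of Hausdorff dimension less than one. In the opposite direction, a generic real-analytic table has uncountably many invariant curves of irrational rotation number which are $C^1$ but nowhere $C^{1+\alpha}$.
\end{abstract}
\maketitle

\section{Introduction}
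By Birkhoff's theorem \cite{birkhoff}, an essential invariant curve of an area-preserving twist map is a Lipschitz graph. The dynamics on it is therefore given by a bi-Lipschitz circle homeomorphism, which is not regular enough for Denjoy's theorem to apply. Mather asked whether a curve with irrational rotation number can carry a wandering interval, or fail to be $C^1$, when the twist map is smooth or analytic (see \cite[p.~167]{mather86} and \cite[Section 3.1]{MY}).

Most of the progress has come from examples. Herman \cite{herman} found wandering intervals for maps of class $C^{3-\varepsilon}$. Non-differentiable curves were built by Arnaud \cite{arnaudC2} in class $C^2$ and, with minimal dynamics, by Avila and Fayad \cite{AF} in class $C^1$. Recently Wang \cite{wang1,wang2} constructed a $C^\infty$ twist map with a non-differentiable curve having wandering intervals, and left the analytic case open. For billiards, Baranzini \cite{baranzini} produced smooth tables with singular curves of rotation number $\frac12$. Little is known about the curves of a general map. They are $C^1$-regular almost everywhere, both for the Lebesgue measure \cite{arnaud09} and, in the irrational case, for the invariant measure \cite{AB}.

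Wang's example shows that smoothness alone does not yield a Denjoy theorem. The same happens for circle homeomorphisms with critical points \cite{hall}. There, however, Yoccoz \cite{yoccoz} proved that a counterexample needs an infinitely flat critical point, so that counterexamples have infinite codimension. We show that this last conclusion holds for twist maps and for billiards, in every regularity class including the analytic one. In finite smoothness we also obtain H\"older bounds for the conjugacy. Finally, we show that irrational curves with no H\"older gain over $C^1$ exist for analytic tables, and that they do so generically.

Section \ref{sec:example} describes the difficulty and the method on an example, and Section \ref{sec:main} contains the statements. Theorems \ref{thm:denjoy}, \ref{thm:holder} and \ref{thm:rough} are proved in Sections \ref{sec:denjoy}, \ref{sec:holder} and \ref{sec:rough}.

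\subsection{A motivating example}\label{sec:example}
One might hope that a perturbation removes every curve not covered by KAM theory. This fails already for families with one parameter.

\begin{ex}\label{ex:standard}
Let $V_b(x)=b\cos 2\pi x+\Phi(x)$, where $b\in[0,1]$ and $\Phi$ is any $C^8$-small periodic function, and consider
\[
(x,y)\mapsto \big(x+y+V_b'(x),\,y+V_b'(x)\big).
\]
Invariant curves correspond to lifts $g$ of circle homeomorphisms such that $g+g^{-1}=2\,\id+V_b'$. For $b=0$ there is one whose rotation number is the golden mean, by the KAM theorem. For $b=1$ there is none, because $2\,\id+V_1'$ is not increasing. The equation bounds the Lipschitz constants of $g^{\pm1}$, so there is a largest $b$ for which the golden curve exists. That curve does not persist when $b$ increases, and no choice of $\Phi$ gets rid of it. Numerical work \cite{OP} indicates that such \emph{critical} curves are not smooth, but are H\"older conjugate to the rotation.
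\end{ex}

The idea for ruling out a wandering interval $J$ on such a curve is the following. Orbits on an invariant curve minimize the action, and those through $J$ come very close to each other in the past and in the future. They give a whole interval of almost minimizers for a single variational problem with fixed endpoints. Under a random perturbation, the probability of this is smaller than any power of the error. On the other hand, only polynomially many variational problems have to be considered, although there are uncountably many rotation numbers and parameters.

\subsection{Main results}\label{sec:main}
Let $\T=\R/\Z$ and let $\cI\subset\R$ be an open interval. A \emph{generating function} is a $C^2$ function $H(x,x')$, defined for $x'-x\in\cI$, with $H(x+1,x'+1)=H(x,x')$. We call it \emph{twist} if $\partial_{12}H<0$. It then defines the exact symplectic map $T:(x,-\partial_1H)\mapsto(x',\partial_2H)$. An \emph{invariant curve} of $H$ is the increasing lift $g$ of a bi-Lipschitz homeomorphism of $\T$ such that $g(x)-x\in\cI$ and
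\begin{equation}\label{eq:curve}
\psi(x):=-\partial_1H(x,g(x))=\partial_2H(g^{-1}(x),x)\qquad\text{for all }x.
\end{equation}
We identify $g$ with the $T$-invariant graph of $\psi$. For twist diffeomorphisms of $\T\times\R$ and for billiard maps, Birkhoff's theorem shows that every essential invariant curve in the open phase cylinder has this form. The curve is \emph{minimal} if $g$ is conjugate to an irrational rotation.

Given a function $V$ on $\T$ we set
\[
H^V(x,x')=H(x,x')+a(x'-x)\,V\big(\mu(x,x')\big).
\]
All our statements cover the following two cases.
\begin{itemize}
\item \emph{Potentials.} Here $H$ is any twist generating function, $a=1$ and $\mu(x,x')=x$.
\item \emph{Tables.} Here $\cI=(0,1)$, $a(u)=-2\sin\pi u$, $\mu(x,x')=\frac{x+x'}{2}$ and $H=a(x'-x)\,h(\mu(x,x'))$, where $h$ is the support function of a convex table with positive curvature radius $h+h''/4\pi^2$. This $H$ is twist and generates the billiard map on oriented lines, $2\pi x$ being the angle of the normal to the line (see \cite{BM}). Thus $H^V$ corresponds to the support function $h+V$.
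\end{itemize}

A \emph{family} is a collection $(H_b)_{b\in[0,1]^d}$ of such functions, with $d\ge0$, which is Lipschitz in $b$, uniformly for $x'-x$ in any compact subset of $\cI$. We fix any sequence $\sigma_0\ge\sigma_1\ge\dots>0$ with $\sum k^3\sigma_k<\infty$ and independent standard Gaussian variables $(\zeta_k)_{k\in\Z}$, and we define
\[
\Phi(t)=\sigma_0\zeta_0+\sum_{k\ge1}\sigma_k\big(\zeta_k\cos2\pi kt+\zeta_{-k}\sin 2\pi kt\big).
\]
Almost surely $\Phi$ is $C^3$. The $\sigma_k$ may be as small as we like. For instance, $\Phi$ is entire when $\sigma_k=\varepsilon e^{-k^2}$.

\begin{thm}\label{thm:denjoy}
Let $(H_b)$ be any family. Almost surely, for every $b$ such that $H_b^\Phi$ is twist, every invariant curve of $H_b^\Phi$ is minimal.
\end{thm}

This is what we mean by infinite codimension, in the spirit of prevalence \cite{HSY}. To state a topological version, let $\mathcal O_R$, for $0<R\le\infty$, be the Fr\'echet space of real functions on $\T$ which extend holomorphically to $|\operatorname{Im}t|<R$. In a given space of functions, we denote by $\cU$ the open set of those $V$ for which $H^V$ is twist.

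\begin{cor}\label{cor:generic}
In each of the spaces $C^r(\T)$, $2\le r\le\infty$, and $\mathcal O_R$, there is a residual set of $V\in\cU$ for which all invariant curves of $H^V$ are minimal.
\end{cor}

When the $\sigma_k$ decay polynomially, the conclusion becomes quantitative.

\begin{thm}\label{thm:holder}
Suppose that each $H_b$ is $C^3$ and that $\sigma_k\ge\varepsilon k^{-r}$ for some $\varepsilon>0$ and all $k\ge1$. Set $\gamma=1/(2r)$. Almost surely, for every $b$ such that $H_b^\Phi$ is twist and every invariant curve of $H_b^\Phi$,
\begin{itemize}
\item the rotation number is Diophantine,
\item the conjugacy to the rotation and its inverse are H\"older continuous with exponent $\gamma^3$,
\item the curve is differentiable outside a set of Hausdorff dimension at most $1-\gamma^6/12$.
\end{itemize}
\end{thm}

In particular, for almost every such $\Phi$ the critical curve of Example \ref{ex:standard} has a bi-H\"older conjugacy. The exponents are certainly not optimal, but they do not depend on the family or on the number of parameters.

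We turn to singular curves. An invariant curve of a real-analytic $H$ is a \emph{KAM curve} if $g$ is conjugate to a Diophantine rotation by a real-analytic diffeomorphism.

\begin{thm}\label{thm:rough}
Let $H$ be real-analytic and $0<R\le\infty$. For a residual set of $V\in\cU\subset\mathcal O_R$, every $C^1$-neighbourhood of every KAM curve of $H^V$ contains uncountably many invariant curves which are minimal and $C^1$, but are not $C^{1+\alpha}$ on any arc, for any $\alpha>0$. In particular, a generic real-analytic table has such curves arbitrarily close to the boundary of the phase cylinder.
\end{thm}

\begin{rem}
The use of the concavity of the minimal action to limit the set of minimizers goes back to Ma\~n\'e \cite{mane} and, for families, to Bernard and Contreras \cite{BC}. Step 3 in the proof of Proposition \ref{prop:towers} is a quantitative form of their argument. A dimension count covering all cohomology classes at once was used by Cheng and Yan \cite{CY} for barrier functions. In the proof of Theorem \ref{thm:rough}, the perturbation vanishing on a minimal periodic orbit is in the spirit of \cite{mather88,forni}, and Baire arguments on the closure of the KAM curves go back to Herman \cite{herman}. Koch \cite{koch} obtained, with computer assistance, analytic Hamiltonians with an invariant torus whose \emph{conjugacy} is not differentiable. We know of no earlier analytic area-preserving twist map with an irrational invariant \emph{curve} that belongs to no class $C^{1+\alpha}$.
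\end{rem}

\begin{rem}
We do not decide whether some exceptional analytic map has an irrational curve with a wandering interval, or one that is not $C^1$. Nor do we prove that all curves of a typical map are $C^1$. The proof of Theorem \ref{thm:holder} needs the polynomial lower bound on $\sigma_k$, so it concerns perturbations of finite, though arbitrarily high, smoothness.
\end{rem}

\section{Proof of Theorem \ref{thm:denjoy}}\label{sec:denjoy}
Let $\cJ\subset\cI$ be a compact interval with rational endpoints and $M\ge1$ an integer. An invariant curve $g$ of a twist $H$ has \emph{type} $(\cJ,M)$ if
\begin{itemize}
\item $g$ and $g^{-1}$ are $M$-Lipschitz,
\item the values of $g-\id$ lie in $\cJ$, at distance at least $1/M$ from its endpoints,
\item $|\partial_{12}H|\le M$ where $x'-x\in\cJ$.
\end{itemize}
There are countably many types, and every invariant curve has at least one. We write $\mu_g(x)=\mu(x,g(x))$. This is the lift of a circle homeomorphism, with slopes between $1/2$ and $M$.

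Given $Q\ge1$, a \emph{class} is the set $\cX$ of all $\bx=(x_0,\dots,x_Q)$ with steps $x_{k+1}-x_k\in\cJ$ which satisfy one fixed boundary condition of the form
\[
x_0=y,\ x_Q=z\quad(y,z\in\R)\qquad\text{or}\qquad x_Q=x_0+p\quad(p\in\Z).
\]
We work modulo integer translations, so classes are compact. The \emph{action} is $W(\bx)=\sum_{k<Q}H(x_k,x_{k+1})$, and $\bx\in\cX$ is an \emph{$\epsilon$-minimizer} if $W(\bx)\le\min_\cX W+\epsilon$. The next lemma is the classical calibration argument.

\begin{lemma}\label{lem:calibration}
Let $g$ be an invariant curve of type $(\cJ,M)$. There are a function $\tilde H$ and a constant $c>0$ such that
\[
c\,|x'-g(x)|^2\le\tilde H(x,x')\le M^2|x'-g(x)|^2\qquad\text{for }x'-x\in\cJ,
\]
and $W(\bx)-\sum_{k<Q}\tilde H(x_k,x_{k+1})$ is constant on every class.
\end{lemma}

\begin{proof}
Let $S$ be a primitive of $\psi$ on $\R$. By \eqref{eq:curve}, the Lipschitz function $H(x,g(x))+S(x)-S(g(x))$ has zero derivative almost everywhere, so it equals a constant $c_0$. Set $\tilde H(x,x')=H(x,x')+S(x)-S(x')-c_0$. The last claim holds because $S(x_Q)-S(x_0)$ is constant on every class. Moreover $\partial_2\tilde H(x,v)=\partial_2H(x,v)-\partial_2H(g^{-1}(v),v)$, and hence
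\[
\tilde H(x,x')=\int_{g(x)}^{x'}\int_x^{g^{-1}(v)}\big(-\partial_{12}H(u,v)\big)\,du\,dv .
\]
In the domain of integration, $v-u$ lies between $v-x\in\cJ$ and $v-g^{-1}(v)\in\cJ$. Both bounds follow.
\end{proof}

Let $N\ge1$ be an integer and $B$ an open interval with $|B|\le1$. We say that $B,g(B),\dots,g^{Q-1}(B)$ are the \emph{floors} of an \emph{$N$-tower} if they are pairwise disjoint in $\T$, if $Q\le 2N$, and if one of the following holds:
\begin{itemize}
\item[(a)] $|B|\le 1/N$ and $|g^Q(B)|\le1/N$,
\item[(b)] for some $p\in\Z$ we have $|g^Q(x)-x-p|\le1/N$ for all $x\in B$.
\end{itemize}
Theorems \ref{thm:denjoy} and \ref{thm:holder} both rest on the fact that typical maps have no tower with a long floor.

\begin{prop}\label{prop:towers}
Fix a family and a type $(\cJ,M)$. There is a constant $C_0$ such that, almost surely, the following holds for all large $n$. If $H_b^\Phi$ is twist, $g$ is an invariant curve of $H_b^\Phi$ of type $(\cJ,M)$ and $N\ge\sigma_n^{-2}$, then every floor of every $N$-tower of $g$ is shorter than $C_0/n$.
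\end{prop}

\begin{proof}
Set $m=6d+16$ and $C_0=2(2L+m+2)$, where the integer $L$ is chosen in Step 2. The constants $C$, and those implied by $O(\cdot)$, depend only on the family and the type. We take $n$ large. In particular $\sigma_n\le1/n$, so that $N\ge n^2$. Fix $n$ and $N$, and suppose that for some $b$ and $g$ an $N$-tower has a floor $J=g^i(B)$ with $|J|\ge C_0/n$. We shall bound the probability of this event.

\smallskip
\emph{Step 1: test functions.} The normalized Fej\'er kernel
\[
F_n(t)=\Big(\frac{\sin\pi nt}{n\sin\pi t}\Big)^2
\]
is a trigonometric polynomial of degree $n-1$. It equals $1$ at $0$ and vanishes at the other points of $\frac1n\Z/\Z$. It satisfies $0\le F_n\le1$, $|F_n'|\le2\pi n$ and
\begin{equation}\label{eq:fejer}
F_n(t)+|F_n'(t)|\le\frac{C}{nt^2}\qquad\text{for }\frac1n\le|t|\le\frac12 .
\end{equation}
Since $|\mu_g(J)|\ge|J|/2$, there is an integer $l$ with $[\frac{l-L}n,\frac{l+m+L}n]\subset\mu_g(J)$. Put $t_j=(l+j)/n$ for $0\le j\le m$, and $\phi_j=F_n(\cdot-t_j)$ for $1\le j\le m$. For $\bx=(x_0,\dots,x_Q)$ define $G(\bx)\in\R^m$ by
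\[
G_j(\bx)=\sum_{k<Q}a(x_{k+1}-x_k)\,\phi_j\big(\mu(x_k,x_{k+1})\big).
\]
Adding $\sum s_j\phi_j$ to the perturbation adds $\langle s,G(\bx)\rangle$ to the action.

For $0\le j\le m$, let $\bx^j$ be the orbit segment of $g$ with $\mu_g(x^j_i)=t_j$. Along an orbit segment we have $G_\nu(\bx)=\sum_{k<Q}(A\phi_\nu)(\mu_g(x_k))$, where $A=a\circ(g-\id)\circ\mu_g^{-1}$ is periodic and $C$-Lipschitz, and $1/C\le|A|\le C$. The points $\mu_g(x_k^j)$ and $\mu_g(x_k^0)$ lie in $\mu_g(g^k(B))$, and these intervals are pairwise disjoint in $\T$. Hence the terms with $k\ne i$ contribute to $G_\nu(\bx^j)-G_\nu(\bx^0)$ at most
\[
\int_{\T\setminus\mu_g(J)}|(A\phi_\nu)'|\le \frac CL,
\]
by \eqref{eq:fejer}. Denoting by $e_1,\dots,e_m$ the standard basis of $\R^m$, we obtain
\begin{equation}\label{eq:simplex}
G(\bx^j)-G(\bx^0)=A(t_j)\,e_j+O(1/L),\qquad 1\le j\le m .
\end{equation}

\smallskip
\emph{Step 2: reduction to finitely many variational problems.} In case (a), choose $y,z\in\frac1N\Z$ within $1/N$ of every point of $B$ and of $g^Q(B)$ respectively, and replace the endpoints of each $\bx^j$ by $y$ and $z$. In case (b), replace $x_Q^j$ by $x_0^j+p$. The resulting configurations $\hat\bx^0,\dots,\hat\bx^m$ lie in one class $\cX$. By Lemma \ref{lem:calibration} they are $CN^{-2}$-minimizers for $H_b^\Phi$. Choose $b'$ with $|b-b'|\le N^{-3}$ in a fixed net of $[0,1]^d$ with $O(N^{3d})$ points. Since $Q\le2N$, the $\hat\bx^j$ are $\epsilon$-minimizers for $H_{b'}^\Phi$, where $\epsilon=CN^{-2}$.

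Moving the endpoints changes $G$ by $O(n/N)=O(1/n)$. By \eqref{eq:simplex} we can therefore fix $L$ and $\rho>0$, depending only on $m$ and on the type, so that for large $n$ the convex hull of the $G(\hat\bx^j)$ contains a closed ball of radius $2\rho$. As $|G|\le CN$, it contains the closed ball of radius $\rho$ around some point $\bv$ of a fixed set with $O(N^m)$ elements.

We call $(l\bmod n,\cX,b',\bv)$ a \emph{label}. The class $\cX$ is given by $(Q,\,y\bmod1,\,z-y)$ or by $(Q,p)$, so it takes $O(N^4)$ values. Thus there are $O(N^{m+3d+5})$ labels, and their list does not depend on $\Phi$. A label determines the $\phi_j$ and $G$. We associate to it the set $Z$ of those $V\in C^0(\T)$ with the following property: for every unit vector $u\in\R^m$ there is an $\epsilon$-minimizer $\bx\in\cX$ for $H_{b'}^V$ such that
\[
\langle u,G(\bx)-\bv\rangle\ge\rho .
\]
The set $Z$ is closed, since $\cX$ is compact. We have shown that $\Phi\in Z$ for some label.

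\smallskip
\emph{Step 3: each $Z$ is thin.} Suppose that $V$ and $V_1=V+\sum s_j\phi_j$ both belong to $Z$, with $s\neq0$. Let $W$ be the action of $H_{b'}^V$. Choose $\epsilon$-minimizers $\bx$ for $V$ and $\bx'$ for $V_1$ such that
\[
\langle s,G(\bx)-\bv\rangle\le-\rho|s|,\qquad\langle s,G(\bx')-\bv\rangle\ge\rho|s| .
\]
Adding the inequalities
\[
W(\bx)\le W(\bx')+\epsilon,\qquad W(\bx')+\langle s,G(\bx')\rangle\le W(\bx)+\langle s,G(\bx)\rangle+\epsilon,
\]
we find $|s|\le\epsilon/\rho$.

Adding $\phi_j$ to $\Phi$ translates the standard Gaussian vector $(\zeta_k)_{|k|<n}$ by a vector $w_j$. By Parseval's identity $|w_j|\le\sqrt2/\sigma_n\le\sqrt{2N}$. The $w_j$ span a space of dimension $m$. We condition on the component of the Gaussian vector orthogonal to this space, and on all $\zeta_k$ with $|k|\ge n$. The remaining component is a standard Gaussian in dimension $m$, so its density is at most $1$. The event $\Phi\in Z$ confines it to a set of diameter at most $C\epsilon\sqrt N\le CN^{-3/2}$. Hence
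\[
\mathbb P(\Phi\in Z)\le CN^{-3m/2}.
\]
The sum over all labels is at most $CN^{3d+5-m/2}=CN^{-3}$, and the sum over $N\ge n^2$ is then at most $Cn^{-4}$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:denjoy}]
Almost surely, the conclusion of Proposition \ref{prop:towers} holds for all types at once. Then, for any invariant curve $g$, no interval can be a floor of an $N$-tower for arbitrarily large $N$.

Suppose that $J$ is a wandering interval, that is, an open interval whose iterates are pairwise disjoint in $\T$. Given $N$, let $i,j\ge1$ be the least integers with $|g^{-i}(J)|\le1/N$ and $|g^j(J)|\le1/N$. Fewer than $N$ iterates of $J$ are longer than $1/N$, so $i+j\le N+1$. Thus $J$ is a floor of an $N$-tower satisfying (a), with $B=g^{-i}(J)$ and $Q=i+j$. This is a contradiction.

A circle homeomorphism without wandering intervals is either minimal or of finite order. If $g$ had order $Q$ on $\T$, a fixed short interval would be a floor of an $N$-tower satisfying (b) for every $N\ge Q$. Hence $g$ is minimal.
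\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Fix a type and an integer $j\ge1$. Consider the set of $V\in\cU$ for which $H^V$ has a curve $g$ of this type such that either $g^j$ is the identity of $\T$, or $g$ has a wandering interval of length at least $1/j$. By the Arzel\`a--Ascoli theorem this set is closed in $\cU$. Applying Theorem \ref{thm:denjoy} to any $H^{V}$, with $d=0$, $\sigma_k=\varepsilon e^{-k^2}$ and $\varepsilon$ small, we see that it has empty interior. Outside these countably many sets all invariant curves are minimal.
\end{proof}

\section{Proof of Theorem \ref{thm:holder}}\label{sec:holder}
Fix $\Phi\in C^3$ for which Proposition \ref{prop:towers} holds for all types, and an invariant curve $g$ of a twist $H=H_b^\Phi$. In this section the constants may depend on $H$ and $g$. Taking $n=\lfloor(\varepsilon^2N)^\gamma\rfloor$ in Proposition \ref{prop:towers}, we see that for every $N\ge1$
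\begin{equation}\label{eq:floors}
\text{all floors of all $N$-towers have length at most }CN^{-\gamma}.
\end{equation}
Since $g$ is minimal, $g(\chi(\theta))=\chi(\theta+\omega)$ for the lift $\chi$ of a circle homeomorphism and an irrational $\omega$. Let $p_n/q_n$ be the convergents of $\omega$, and set
\[
\beta_n=|q_n\omega-p_n|,\qquad D_n(x)=|g^{q_n}(x)-x-p_n| .
\]
The values of $D_n$ are the lengths of the images under $\chi$ of the intervals of length $\beta_n$. The mean of $D_n\circ\chi$ is $\beta_n$, so $\min D_n\le\beta_n$. We use three standard facts:
\begin{itemize}
\item $1/(2q_{n+1})<\beta_n<1/q_{n+1}$,
\item any $q_{n+1}$ consecutive points of an orbit of the rotation are $\beta_n$-separated,
\item any $2q_{n+1}$ consecutive points meet every half-open interval of length $\beta_n$.
\end{itemize}

\begin{lemma}\label{lem:bounds}
For large $n$ we have $c\,q_{n+1}^{-1/\gamma}\le D_n\le Cq_{n+1}^{-\gamma}$ and $q_{n+1}\le Cq_n^{1/\gamma^2}$.
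\end{lemma}

\begin{proof}
Let $I\subset\T$ be the image under $\chi$ of a half-open interval of length $\beta_n$, chosen so that $|I|=\min D_n$. Then $N=\lfloor1/|I|\rfloor\ge q_{n+1}$. Cut $\T$ at the points of $g^k(\partial I)$, $|k|\le2q_{n+1}$, and let $J$ be one of the resulting open intervals. For $|k|\le 2q_{n+1}$, the interval $g^k(J)$ is either contained in $I$ or disjoint from it. Let $i\ge0$ and $j\ge1$ be the least integers with $g^{-i}(J)\subset I$ and $g^j(J)\subset I$. Then $Q=i+j$ is the first return time to $I$ of every point of $B=g^{-i}(J)$. It follows that $Q\le2q_{n+1}\le2N$ and that $B,\dots,g^{Q-1}(B)$ are pairwise disjoint. So $J$ is a floor of an $N$-tower satisfying (a), and \eqref{eq:floors} gives $|J|\le C|I|^\gamma$.

There are at most $10q_{n+1}$ intervals $J$. Hence $1\le Cq_{n+1}|I|^\gamma$, which is the lower bound on $D_n$. The image under $\chi$ of an interval of length $\beta_n$ contains at most $20$ cut points. Hence $D_n\le C|I|^\gamma\le Cq_{n+1}^{-\gamma}$.

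Now let $N=\lfloor1/\max D_n\rfloor$, so that $N\ge c\,q_{n+1}^\gamma$. Some open interval of length $1/(2q_n)<\beta_{n-1}$ has an image $B$ under $\chi$ with $|B|\ge1/(2q_n)$. The intervals $B,\dots,g^{q_n-1}(B)$ are pairwise disjoint in $\T$. If $N\ge q_n$, they form an $N$-tower satisfying (b), and \eqref{eq:floors} gives $N\le Cq_n^{1/\gamma}$. This inequality is trivial if $N<q_n$. The last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
The bound on $q_{n+1}$ says that $\omega$ is Diophantine. If $\beta_{n+1}\le|\theta-\theta'|\le\beta_n$ with $n$ large, Lemma \ref{lem:bounds} gives
\[
c'|\theta-\theta'|^{1/\gamma^3}\le c\,q_{n+2}^{-1/\gamma}\le|\chi(\theta)-\chi(\theta')|\le Cq_{n+1}^{-\gamma}\le C'|\theta-\theta'|^{\gamma^3}.
\]
This proves the second claim. It also shows that
\begin{equation}\label{eq:equicont}
|g^k(x+t)-g^k(x)|\le C\eta,\qquad\eta=t^{\gamma^6},
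\end{equation}
for all $k\in\Z$, all $x$ and all $t\in(0,1)$.

We next prove that, with $\alpha=\gamma^6/12$,
\begin{equation}\label{eq:besov}
\int_\T|g'(x+t)-g'(x)|\,dx\le Ct^\alpha .
\end{equation}
For almost every $x$, all the derivatives $u_k=(g^k)'(x)$ and $v_k=(g^k)'(x+t)$ exist and are positive. Consecutive terms have ratio between $1/M$ and $M$. Differentiating \eqref{eq:curve} along the orbit $x_k=g^k(x)$ gives the Jacobi equation
\[
\lambda_ku_{k+1}+\lambda_{k-1}u_{k-1}=c_ku_k,
\]
where $\lambda_k=-\partial_{12}H(x_k,x_{k+1})\in[1/C,C]$ and $c_k=\partial_{22}H(x_{k-1},x_k)+\partial_{11}H(x_k,x_{k+1})$. By \eqref{eq:equicont} and since $H$ is $C^3$, the sequence $v_k$ satisfies the same equation up to an error $O(\eta v_k)$. So the Wronskian $w_k=\lambda_k(u_kv_{k+1}-u_{k+1}v_k)$ satisfies
\[
|w_k-w_{k-1}|\le C\eta\,u_kv_k,\qquad\frac{v_{k+1}}{u_{k+1}}-\frac{v_k}{u_k}=\frac{w_k}{\lambda_ku_ku_{k+1}} .
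\]
Let $N=\lceil\eta^{-1/3}\rceil$. Each $u_k$ and each $v_k$ has integral $1$ in $x$. Therefore, outside a set of measure $O(N^{-1/4})$,
\[
\sum_{|k|\le N}(u_k+v_k)\le N^{5/4}.
\]
For such $x$ we get $|w_k-w_0|\le C\eta N^{5/2}\le CN^{-1/2}$ whenever $|k|\le N$. Moreover $u_k\le2N^{1/4}$ for at least half of the indices $-N\le k<0$. Thus
\[
\sum_{k=-N}^{-1}\frac1{\lambda_ku_ku_{k+1}}\ge cN^{1/2},\qquad\text{while}\qquad\sum_{k=-N}^{-1}\frac{w_k}{\lambda_ku_ku_{k+1}}=1-\frac{v_{-N}}{u_{-N}}<1 .
\]
Hence one of these $w_k$ is at most $CN^{-1/2}$, and so $w_0=\lambda_0(g'(x+t)-g'(x))\le CN^{-1/2}$. Exchanging $x$ and $x+t$ bounds the opposite difference. Since $g'$ is bounded, the integral in \eqref{eq:besov} is $O(N^{-1/4})=O(t^\alpha)$.

Finally, consider the $2^j$ arcs $I$ made of three consecutive dyadic intervals of length $2^{-j}$, and set $o(I)=|I|^{-2}\int_I\int_I|g'(x)-g'(x')|\,dx\,dx'$. By \eqref{eq:besov}, $\sum_Io(I)\le C2^{j(1-\alpha)}$. Given $\delta>0$, at most $C2^{j(1-\alpha+\delta)}$ of these arcs have $o(I)>2^{-j\delta}$. The points which lie in such an arc for infinitely many $j$ form a set of dimension at most $1-\alpha+\delta$. At any other point, the quantities $o(I)$ are summable along the nested arcs whose middle interval contains it. Such a point is a Lebesgue point of $g'$, so $g$ and $\psi$ are differentiable there. Letting $\delta\to0$ completes the proof.
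\end{proof}

\section{Proof of Theorem \ref{thm:rough}}\label{sec:rough}
The singular points in \cite{baranzini} are corners at hyperbolic periodic points. Here we find KAM curves which pass so close to such a point that they turn by an angle much larger than any power of the distance. We use three classical results on real-analytic exact symplectic maps.

\begin{itemize}
\item[(N)] \emph{Birkhoff normal form} (see e.g.\ \cite{krikorian}). Near a KAM curve with rotation number $\omega$ there are real-analytic symplectic coordinates $(\theta,r)$ in which the curve is $\{r=0\}$ and
\[
T(\theta,r)=(\theta+\omega+\nu(r),r)+O(r^{20}).
\]
Here $\nu$ is a polynomial, $\nu(0)=0$, and $\nu'(0)>0$ by the twist condition.

\item[(A)] \emph{Averaging} (\cite{neishtadt}, see \cite[Theorem 5.1]{GV}). Let $F$ be $O(\epsilon)$-close to the identity on a fixed complex neighbourhood of a closed annulus. Then, on a fixed smaller neighbourhood, $F$ is $O(e^{-c/\epsilon})$-close to the time-one map of a real-analytic Hamiltonian vector field $X=F-\id+O(\epsilon^2)$.

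\item[(K)] \emph{KAM theorem} (see \cite{LGJV}, and \cite{FHL} for explicit constants). A KAM curve persists under small analytic perturbations, and moves little in the $C^1$ topology. The smallness condition is polynomial in the data, which gives an absolute constant $\kappa$ with the following property for small $\eta$. Let $\Omega$ be real-analytic on $|I|<\eta$, with $|\Omega|\le1/\eta$ and $|\Omega'(0)|\ge\eta$. Let $F$ be $\eta^\kappa$-close to $(\varphi,I)\mapsto(\varphi+\Omega(I),I)$ on $|\operatorname{Im}\varphi|,|I|<\eta$. Then $F$ has an invariant analytic graph of $C^1$ norm less than $\eta$, on which it is analytically conjugate to a Diophantine rotation. (One starts from a circle $I=I_1$ with $|I_1|\le\eta^5$ and $|q\Omega(I_1)-p|\ge\eta^7q^{-2}$ for all $p\in\Z$, $q\geq1$.)
\end{itemize}

We denote by $[\,\cdot\,]_\alpha$ the H\"older seminorm on $\T$. Theorem \ref{thm:rough} will follow from the next proposition.

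\begin{prop}\label{prop:corner}
Let $g$ be a KAM curve of a real-analytic twist $H$. There are trigonometric polynomials $V_q\to0$ in $\mathcal O_\infty$ and KAM curves $g_q$ of $H^{V_q}$ such that $g_q\to g$ in $C^1$ and $[g_q']_\alpha\to\infty$ for every $\alpha\in(0,1]$.
\end{prop}

\begin{proof}
Let $(\theta,r)$ be given by (N), and write $x=\chi(\theta)$ on the curve $\{r=0\}$. Choose a type $(\cJ,M)$ whose conditions hold for $g$ with strict inequalities. We let $p/q$ run over the convergents of $\omega$, with $q$ large. Constants do not depend on $q$.

\smallskip
\emph{Step 1: the perturbation.} Let $\bar\bx$ minimize the action of $H$ on the class $\cX=\{x_q=x_0+p\}$. The configuration $x_k=\chi(kp/q)$ belongs to $\cX$ and satisfies $|x_{k+1}-g(x_k)|\le Cq^{-2}$. By Lemma \ref{lem:calibration}, $\sum_k|\bar x_{k+1}-g(\bar x_k)|^2\le Cq^{-3}$. So the steps of $\bar\bx$ are interior to $\cJ$, and $\bar\bx$ gives a periodic orbit $(\theta_k,r_k)$ of $T$ with $r_k=O(q^{-3/2})$. By (N), the increments $\theta_{k+1}-\theta_k$ agree up to $O(q^{-29})$, and thus $\theta_k=\theta_0+kp/q+O(q^{-28})$. It follows that the points
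\[
t_k=\mu(\bar x_k,\bar x_{k+1})=\mu_g(\chi(\theta_k))+O(q^{-3/2}),\qquad 0\le k<q,
\]
form a $(c/q)$-separated subset $\mathcal T$ of $\T$. Define
\[
V_q(t)=\pm e^{-q^{3/2}}\prod_{k<q}\sin^2\pi(t-t_k),
\]
with the sign of $a$. On any fixed complex strip $|V_q|\le e^{-q}$ for large $q$, while on the real line $|V_q(t)|\ge e^{-2q^{3/2}}\dist(t,\mathcal T)^2$.

Let $f$ be any invariant curve of $H^{V_q}$ of type $(\cJ,M)$, and put $D(x)=f^q(x)-x-p$. We claim that
\begin{equation}\label{eq:corner}
|D(x)|\ge c\,e^{-q^{3/2}}\dist(\mu_f(x),\mathcal T)\qquad\text{for all }x .
\end{equation}
We may assume $|D(x)|\le1/M$. Then $(x,f(x),\dots,f^{q-1}(x),x+p)$ belongs to $\cX$, and by Lemma \ref{lem:calibration} it is an $M^2D(x)^2$-minimizer for $H^{V_q}$. On the other hand $H^{V_q}\ge H$, with equality along $\bar\bx$. So its action exceeds that of $\bar\bx$ by at least $c|V_q(\mu_f(x))|$. This proves \eqref{eq:corner}.

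\smallskip
\emph{Step 2: a KAM curve close to the separatrix.} Let $T_q$ be the map generated by $H^{V_q}$. Choose $\bar r=O(q^{-2})$ with $\omega+\nu(\bar r)=p/q$, and write $r=\bar r+q^{-10}u$. Set $\epsilon=\nu'(\bar r)q^{-9}$ and $F=T_q^q-(p,0)$. On a fixed complex neighbourhood of $\{|u|\le2\}$, (N) gives
\[
T_q(\theta,u)=\Big(\theta+\frac pq+\frac{\epsilon u}q+O(q^{-20}),\ u+O(q^{-30})\Big),\qquad F(\theta,u)=(\theta+\epsilon u,u)+O(q^{-19}).
\]
By (A), on a fixed complex neighbourhood $F$ is $O(e^{-cq^9})$-close to the time-$\epsilon$ map of a Hamiltonian $K=\frac12u^2+O(q^{-9})$. In particular $\frac12\le K_{uu}\le2$ on the real annulus. Let $u_0(\theta)$ be the minimum point of $K(\theta,\cdot)$, and let $K(\theta,u_0(\theta))$ attain its maximum $K_*$ at $\theta_*$. Then $z_*=(\theta_*,u_0(\theta_*))$ is a critical point of $K$. Set
\[
E=e^{-q^2},\qquad\Lambda=\{K=K_*+E,\ u>u_0(\theta)\}.
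\]
The set $\Lambda$ is a graph over $\theta$ contained in $|u|<1$, and it passes within $2\sqrt E$ of $z_*$. Since $K_{uu}\ge\frac12$, on $\Lambda$ we have
\begin{equation}\label{eq:speed}
K_u^2\ge E+K_*-K(\theta,u_0(\theta)),\qquad K_u\ge\tfrac12(u-u_0(\theta)).
\end{equation}
The function $K_*-K(\theta,u_0(\theta))$ is non-negative and has bounded second derivative. Hence its derivative $-K_\theta(\theta,u_0(\theta))$ is bounded by a constant times its square root. Together with \eqref{eq:speed}, this gives $|K_\theta|\le CK_u$ on $\Lambda$. So $\Lambda$ has bounded slope.

Since $K_u\ge\sqrt E$ on $\Lambda$, the nearby solution $u=U(\theta,s)$ of $K=K_*+E+s$ is holomorphic for $|\operatorname{Im}\theta|,|s|<cE$, and $|K_u|\ge\frac12\sqrt E$ there. The action-angle variables are
\[
I(s)=\int_0^1\big(U(\theta,s)-U(\theta,0)\big)\,d\theta,\qquad\varphi=\frac1{I'(s)}\int_0^\theta\frac{d\theta}{K_u},
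\]
and they satisfy
\[
c\le I'(0)=\int_0^1\frac{d\theta}{K_u}\le E^{-1/2},\qquad I''(0)=-\int_0^1\frac{K_{uu}}{K_u^3}\,d\theta\le-c .
\]
By Cauchy's estimates and the inverse function theorem, $(\varphi,I)$ are holomorphic symplectic coordinates on $|\operatorname{Im}\varphi|,|I|<E^C$. The change of coordinates and its inverse have derivatives at most $E^{-C}$. The time-$\epsilon$ map of $K$ becomes $(\varphi+\Omega(I),I)$ with $\Omega=\epsilon/I'(s)$, so that $|\Omega'(0)|\ge c\,\epsilon E^{3/2}$.

The error $e^{-cq^9}$ is smaller than any fixed power of $E$. We can therefore apply (K) with $\eta=E^{C'}$, where $C'$ is a large constant. We obtain an analytic $F$-invariant curve $\Gamma$, which is $E$-close to $\Lambda$ in $C^1$ and on which $F$ is analytically conjugate to a Diophantine rotation.

By exactness, $T_q(\Gamma)$ meets $\Gamma$. Both curves are minimal sets of $F$, so they coincide. In the linearizing coordinate on $\Gamma$, the map $T_q$ commutes with an irrational rotation, so it is a rotation. It is Diophantine because its $q$-th power is. In the variables $(\theta,r)$, the curve $\Gamma$ is $O(q^{-2})$-close to $\{r=0\}$ in $C^1$. It therefore defines a KAM curve $g_q$ of $H^{V_q}$ of type $(\cJ,M)$, and $g_q\to g$ in $C^1$. The point of $\Gamma$ nearest to $z_*$ is moved by $O(\sqrt E)$ under $F$. Thus $D=g_q^q-\id-p$ satisfies
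\[
\min|D|\le C\sqrt E .
\]

\smallskip
\emph{Step 3: the H\"older seminorm.} The function $D$ has no zeros, so $D'(x_*)=0$ at a minimum point $x_*$ of $|D|$. By the chain rule, $[D']_\alpha\le qM^{2q}[g_q']_\alpha$. Let $t=E^{1/4}=e^{-q^2/4}$. On $[x_*,x_*+t]$ we get
\[
|D|\le Ct^2+qM^{2q}[g_q']_\alpha\,t^{1+\alpha}.
\]
The distance between $\mu_{g_q}(x_*)$ and $\mu_{g_q}(x_*+t)$ lies between $t/2$ and $Mt$, and $\mathcal T$ is $(c/q)$-separated. So one of these two points is at distance at least $t/4$ from $\mathcal T$. Comparing with \eqref{eq:corner}, we obtain
\[
c\,e^{-q^{3/2}}\le Ce^{-q^2/4}+qM^{2q}e^{-\alpha q^2/4}\,[g_q']_\alpha .
\]
Hence $[g_q']_\alpha\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Let $\mathcal G$ be the space of lifts $g$ of $C^1$ circle diffeomorphisms such that $g-\id$ takes values in $\cI$. In the $C^1$ topology it is completely metrizable and has a countable basis $(B_i)$. Let $\cU_i$ be the set of $V\in\cU$ for which $H^V$ has a KAM curve in $B_i$. Let $\cU_{ij}$ be the subset where this curve can be chosen with $[g']_{1/j}>j$. Both sets are open, by (K) and the lower semicontinuity of the seminorm. By Proposition \ref{prop:corner}, $\cU_{ij}$ is dense in $\cU_i$, so $\cU_i\setminus\cU_{ij}$ is nowhere dense. Take $V$ outside all these sets and inside the residual set of Corollary \ref{cor:generic}.

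Let $Y$ be the closure in $\mathcal G$ of the set of KAM curves of $H^V$. It is a Baire space, and its elements are minimal $C^1$ invariant curves. By the choice of $V$, the closed sets $Y_j=\{g\in Y:[g']_{1/j}\le j\}$ have empty interior in $Y$. An isolated point of $Y$ would be a KAM curve, and hence an interior point of some $Y_j$. So $Y$ has no isolated points. Consequently every non-empty open subset of $Y$ contains uncountably many curves outside $\bigcup_jY_j$. These curves belong to no class $C^{1+\alpha}$. Neither does any of their arcs, because by minimality finitely many iterates of an arc cover the curve.

Finally, an analytic table has KAM curves arbitrarily close to the boundary of the phase cylinder. This follows from the analytic twist theorem \cite[\S32]{SM}, applied in Lazutkin's coordinates \cite{lazutkin}.
\end{proof}

\end{document}
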